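\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bD}{\mathbf D}
\newcommand{\bX}{\mathbf X}
\newcommand{\bF}{\mathbf F}
\newcommand{\bn}{\mathbf n}
\newcommand{\sT}{\mathsf T}
\newcommand{\sN}{\mathsf N}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fe}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}
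\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On converging shock waves without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Guderley's self-similar converging shock is nonlinearly stable up to finitely many directions, with no symmetry assumption, for the non-isentropic Euler equations in two and three dimensions and for all $\gamma\in(1,3]$. The gas ahead of the shock may move and have positive pressure. As a consequence, every point of every smooth flow is the focus of non-symmetric imploding shocks. Guderley's shock lies on the threshold at which Majda's uniform stability condition fails. The proof rests on a factorization of the boundary condition for the pressure and on the absence of trapped sound rays behind the shock.
\end{abstract}

\tableofcontents

\section{Introduction}

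A spherical shock that runs towards its centre gains strength as its area shrinks, and in an ideal fluid it arrives with infinite pressure behind it. Guderley \cite{Gud} found the self-similar flow that describes this collapse; see also \cite{Laz,Sta}. It is the basic model of focusing in gas dynamics. A real front, however, is never exactly round, and experiments show that departures from symmetry grow near the focus \cite{TKG}. This paper asks which non-symmetric shocks still focus.

We work with the Euler equations of an ideal gas in $\R^n$, $n\in\{2,3\}$:
\begin{equation}\label{euler}
\rho_t+\dv(\rho u)=0,\qquad(\rho u)_t+\dv(\rho u\otimes u)+\nabla p=0,\qquad E_t+\dv((E+p)u)=0.
\end{equation}
Here $E=\frac12\rho|u|^2+\frac p{\gamma-1}$, and $c=\sqrt{\gamma p/\rho}$ is the sound speed. In Guderley's solution the shock lies at $|x|=(-t)^{1/\lambda}$ for $t<0$, where $\lambda>1$. Ahead of it $(\rho,u,p)=(1,0,0)$. Behind it
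\begin{equation}\label{gud}
\bar u=-\frac{x}{\lambda t}V(y),\qquad\bar c=-\frac{|x|}{\lambda t}C(y),\qquad\bar\rho=\bar\rho(y),\qquad y=\log\frac{|x|}{(-t)^{1/\lambda}}.
\end{equation}
Jang, Liu and Schrecker proved that such a solution exists for every $\gamma\in(1,3]$ \cite{JLS}, and continued it past the collapse \cite{JLS2}. Cialdea, Shkoller and Vicol \cite{CSV} obtained it from radial shock-free data. Recently Cialdea \cite{Cia} proved, with computer assistance, that it is nonlinearly stable under radial perturbations when $n=3$ and $\gamma\le\frac53$, allowing a small constant pressure ahead.

Outside symmetry our knowledge comes from approximate models and from numerics, and they disagree on a basic point. In geometrical shock dynamics all angular modes of high degree grow \cite{GBB}, and polygonal fronts persist \cite{SW}. If the same were true of \eqref{euler}, focusing would require infinitely many conditions on the data. Computations with the linearized Euler equations also find growing modes \cite{Bru,WR}, but Murakami, Sanz and Iwamoto \cite{MSI} observed that these stop at a finite degree. We prove that the second picture is correct and that it governs the nonlinear problem.

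\begin{theorem}[Informal statement]\label{informal}
Let $n\in\{2,3\}$ and $\gamma\in(1,3]$.

(i) Guderley's solution has only finitely many non-decaying modes, all angular degrees taken together. Let $N$ be their number.

(ii) Perturb the front, the flow behind it and the flow ahead of it, without any symmetry. The data for which the shock collapses at the origin at $t=0$ and converges to Guderley's solution at a power rate form a Lipschitz graph of codimension $N$.
\end{theorem}

The precise statements are Theorems \ref{linear} and \ref{main}. To our knowledge they give the first imploding shocks without symmetry. We do not compute $N$ and we do not continue the solutions past the collapse. In radial symmetry our theorem does not contain \cite{Cia}, which gives an open set of data in a weaker norm.

For shock-free implosions, stability of finite codimension was proved by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} in radial symmetry and by Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} without it. Chen, Shkoller and Vicol \cite{ChSV} found non-isentropic smooth implosions whose non-radial instabilities can be listed. None of these problems has a free boundary.

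The local theory of multidimensional shocks is due to Majda \cite{Maj1,Maj2}; see also \cite{BGS,Met}. It requires a uniform stability condition. In an ideal gas this holds at every finite Mach number, but at infinite Mach number the shock lies exactly on the D'yakov--Kontorovich threshold: the Lopatinski determinant vanishes at glancing frequencies. Majda's estimates therefore do not apply to Guderley's shock. With positive pressure ahead they apply at each time, but they degenerate as the shock collapses. A large part of this paper is devoted to an estimate that does not degenerate.

\section{Basic structure of the problem and main result}

\subsection{The profile}

Set $\tau=-\lambda^{-1}\log(-t)$ and $\xi=e^\tau x$. Multiply $u$ and $c$ by $\lambda e^{-(\lambda-1)\tau}$, and $p$ by the square of this factor, keeping the same names. With $P=\gamma^{-1}\log p$, $S=\log(p/\rho^\gamma)$ and $\bD=\pa_\tau+(\xi+u)\cdot\nabla$, the system \eqref{euler} becomes
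\begin{equation}\label{ss}
\bD P+\dv u=-\tfrac2\gamma(\lambda-1),\qquad\bD u+c^2\nabla P=-(\lambda-1)u,\qquad\bD S=-2(\lambda-1).
\end{equation}
Guderley's solution is now stationary, with $\bar u=\xi V$, $\bar c=|\xi|C$ and $y=\log|\xi|$. Write
\[
U=1+V,\qquad D=U^2-C^2.
\]
We fix one of the analytic profiles given by \cite[Theorem 2.9]{JLS}. We use only the following properties, so our results hold for any $\gamma>1$ for which a smooth profile has them.

\begin{lemma}\label{profile}
On $y\ge0$ we have $U>0$, $C>0$ and $D'>0$, and $D$ vanishes at one point $y_*>0$. In physical variables the solution extends smoothly to $\{t=0,\ x\ne0\}$, with $\bar\rho,\bar p>0$.
\end{lemma}

\begin{proof}
In the notation of \cite{JLS}, $V'=G/D$ and $C'=F/D$, and $C$ is a positive decreasing function of $V$. The signs of $(F,G,D)$ are $(+,-,-)$ before the sonic point and $(-,+,+)$ after it \cite[Lemmas 3.10 and 7.1]{JLS}. At the sonic point
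\[
V'=\frac{G_V+c_1G_C}{2C(1-c_1)},\qquad C'=c_1V',
\]
where $c_1<0$, $G_C<0$ and $G_V>0$ \cite[Section 3]{JLS}. So $V'>0>C'$ everywhere. Since $U(0)=\frac{\gamma-1}{\gamma+1}$, the first claim follows.

Let $\eta=e^{-\lambda y}=-t/|x|^\lambda$. Near $(V,C)=0$ the equations read $\eta\pa_\eta(V,C)=(V,C)+O(V^2+C^2)$. The right side is analytic and its second component is divisible by $C$. Hence $(V,C)/\eta$ is bounded and solves an ODE that is regular at $\eta=0$, and $C/\eta$ has a positive limit. The mass equation then shows that $\log\bar\rho$ is smooth in $\eta$.
\end{proof}

The profile continues smoothly to small $y<0$, and bars denote this continuation.

\subsection{The shock front problem}

Fix $R\ge4$ so large that, in physical variables, $|\bar u|+\bar c\le R/8$ for $|x|\ge R/2$ and $-1\le t\le0$. Fix $Y\ge\max(y_*+3,\log4R)$ and put $\Omega=[0,Y]\times\Sp^{n-1}$.

An \emph{ambient flow} is a smooth solution $(\rho_0,u_0,p_0)$ of \eqref{euler} on $[-1,0]\times\{|x|\le2\}$ with $\rho_0,p_0>0$ and $\rho_0(0,0)=1$. It is the gas ahead of the shock. By its $C^k$ norm we mean that of $(\rho_0-1,u_0,p_0)$ in physical variables. If this norm is $\eps$, then in self-similar variables all derivatives of $(\rho_0-1,u_0,p_0)$ of order at most $k$ are $O(\eps e^{-\delta_0\tau})$, where $\delta_0=\min(1,\lambda-1)$.

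We write the front as $|\xi|=e^{\phi(\tau,\omega)}$, $\omega\in\Sp^{n-1}$. Behind it we set
\[
\xi=e^{y+\phi}\omega,\qquad X(\tau,y,\omega)=(P,u,S)(\tau,\xi)-(\bar P,\bar u,\bar S)(\xi),\qquad(y,\omega)\in\Omega .
\]
We split $X=(\pi,w)$, where $\pi$ is the first component, and put $\bX=(X,\phi)$. The norm $\|\bX(\tau)\|_{C^m}$ includes derivatives in $\tau$.

Let $\bn$ be the unit normal to the front that points into the shocked gas. Let $W$ be the normal component of $\xi+u_0$ relative to the moving front, and let $\kappa=c_0^2/W^2$ be the inverse square of the Mach number. The Rankine--Hugoniot conditions are
\begin{equation}\label{RH}
u=u_0-J\bn,\qquad\rho=\frac{\rho_0W}{W-J},\qquad p=\frac{2\rho_0W^2-(\gamma-1)p_0}{\gamma+1},\qquad J=\frac{2(1-\kappa)W}{\gamma+1}.
\end{equation}
They give $X|_{y=0}$ as a smooth function of $\omega,\phi,\pa\phi$ and the ambient flow, also at $\kappa=0$. No condition is needed at $y=Y$, where all characteristics leave $\Omega$. All characteristics of the ambient flow enter the front, so the shock does not disturb that flow.

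Smooth data $\bX_0=(X_0,\phi_0)$ at $\tau=0$ are \emph{compatible} if \eqref{ss} and \eqref{RH} have a formal power series solution in $\tau$ with these data. We use the local theory \cite{Maj2,Met,BGS} in the following form.

\begin{quote}
For a small ambient flow, small compatible data give a unique smooth solution on a short time interval. It continues as long as $\|\bX(\tau)\|_{C^2}$ stays small.
\end{quote}

This applies because $p_0>0$, so that the shock is uniformly stable at each finite $\tau$. We use no quantitative information from it.

\begin{remark}\label{borel}
Compatible data are abundant. Take any small smooth $\phi(\tau,\omega)$. The front is non-characteristic, so \eqref{RH} and \eqref{ss} determine all derivatives of $X$ on $y=0$. Any $X_0$ with the resulting Taylor series at $y=0$ is compatible. By Borel's lemma, $X_0$ can be taken small in $C^k$ if $\phi$ and the ambient flow are small in $C^{2k+1}$.
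\end{remark}

Linearizing at Guderley's solution, with the ambient state $(1,0,0)$, gives a problem of the form
\begin{equation}\label{lin}
\pa_\tau X+\cA_0X=f\ \text{ in }\Omega,\qquad X-a_0\pa_\tau\phi-a_1\phi=g\ \text{ on }y=0,
\end{equation}
where $a_1$ is a first order operator on the sphere. We abbreviate it as $\cE\pa_\tau\bX+\cA\bX=\bF$, with $\bF=(f,g)$ and $\cE\bX=(X,-a_0\phi)$. A \emph{mode} is a nonzero smooth solution $e^{s\tau}\bX$ with $\bF=0$. Modes are counted with algebraic multiplicity.

\subsection{Main result and methodology}

\begin{theorem}\label{linear}
For every $A>0$ there are only finitely many modes with $\re s\ge-A$.
\end{theorem}

Let $N$ be the number of modes with $\re s\ge0$. We fix the point and time of collapse, so $N$ includes the $n+1$ translations.

\begin{theorem}\label{main}
There are constants $\delta,\eps_0,\eps_1,C_*>0$, integers $12\le m<k$, and functions $\Psi_1,\dots,\Psi_N\in C_c^\infty((0,Y)\times\Sp^{n-1})$ with the following properties. Take an ambient flow and compatible data $(X_0,\phi_0)$ whose $C^{k+4}$ norms are at most $\eps\le\eps_1$.

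(i) There is $a\in\R^N$, $|a|\le C_*\eps$, such that the solution with data $(X_0+\sum a_i\Psi_i,\phi_0)$ exists for all $\tau\ge0$ and
\begin{equation}\label{decay}
\|\bX(\tau)\|_{C^m}\le C_*\eps e^{-\delta\tau}.
\end{equation}
In physical variables it extends to $\{-1\le t\le0,\ |x|\le R\}\setminus\{(0,0)\}$ and is smooth on either side of the shock $|x|=(-t)^{1/\lambda}e^{\phi}$. Behind the shock,
\begin{equation}\label{phys}
\Big|\frac\rho{\bar\rho}-1\Big|+\Big|\frac p{\bar p}-1\Big|+\frac{|u-\bar u|}{\bar c}\le C_*\eps\big(|t|^{1/\lambda}+|x|\big)^\delta.
\end{equation}

(ii) This $a$ is the only vector for which the solution is global and $\|\bX(\tau)\|_{C^m}\le\eps_0e^{-\delta\tau}$. For a fixed ambient flow, it is a Lipschitz function of $(X_0,\phi_0)\in C^m$.

(iii) Statement (i) also holds for the cold ambient state $(1,0,0)$, with a solution of class $C^{m-4}$ on either side of the shock.
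\end{theorem}

The correction changes neither the initial front nor the data near it. By Remark \ref{borel}, every surface close enough to the unit sphere is therefore the initial position of a shock that focuses.

\begin{corollary}\label{cor}
Let a smooth solution of \eqref{euler} with $\rho,p>0$ be given near a point $(t_*,x_*)$. Near that point, for $t<t_*$, there are solutions with a single non-spherical shock that agree with the given flow ahead of the shock and collapse at $(t_*,x_*)$. The pressure behind the shock is comparable to $(t_*-t)^{2/\lambda-2}$.
\end{corollary}

The proof has three parts.

First, in Sections \ref{sec:wave} and \ref{sec:growth}, we show that derivatives of any order grow at most like $e^{\Gamma\tau}$, with $\Gamma$ independent of the order. The pressure solves a wave equation with a second order boundary condition, as in Blokhin's approach to uniformly stable shocks \cite{BT}. The traces of the pressure lose regularity at infinite Mach number, so we allow velocity and entropy one derivative less than the pressure. To keep them from spoiling the pressure, we estimate its material derivative. This quantity satisfies a third order boundary condition which is a product of three dissipative first order conditions, uniformly in $\kappa\ge0$. The front is handled with Alinhac's good unknown \cite{Ali}.

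Second, in Sections \ref{sec:high} and \ref{sec:decay}, we prove linear decay modulo $N$ modes, with a fixed loss of derivatives. The inequality $D'>0$ means that no sound ray is trapped. Followed backwards, a ray either meets the shock or tends to the sonic sphere $y=y_*$, which acts like the horizon of a black hole. We argue by contradiction with semiclassical measures, following Burq \cite{Bur}. At $y_*$ we use the red-shift mechanism of \cite{DR,Vas}. The rays that graze the shock, where the Lopatinski determinant vanishes, need a separate argument.

Third, in Section \ref{sec:proof}, we interpolate between the decaying low norms and the growing high norms to recover the lost derivatives. The vector $a$ is found by a topological argument, as in \cite{MRRS}.

\section{Wave equation and boundary condition for the pressure}\label{sec:wave}

The letter $Z$ stands for $\pa_\tau$, $\pa_y$ or a rotation field, in the coordinates $(\tau,y,\omega)$. Rotations act on velocities by the Lie derivative. A product $Z^\alpha$ is \emph{tangential} if it contains no $\pa_y$. Tangential products commute with the linearized problem.

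Subtracting the equations of the profile from \eqref{ss} gives a symmetric hyperbolic system
\begin{equation}\label{sym}
A^\mu(y,\omega,\phi,\pa\phi,X)\pa_\mu X=F_0(y,\omega,\phi,X).
\end{equation}
The matrix $A^y$ is invertible away from a small neighbourhood of $y_*$. The equations for $w$ read
\begin{equation}\label{transport}
\bD w=F_1(y,\omega,\phi,\pa\phi,X,\pa\pi).
\end{equation}
From \eqref{ss} we also get $\bD^2P-c^2\Delta P=\nabla c^2\cdot\nabla P+\operatorname{tr}(\nabla u)^2+\lambda\dv u$. Let $\Box$ be the second order part of $\bD^2-c^2\Delta$ in the coordinates $(\tau,y,\omega)$. Then
\begin{equation}\label{wave}
\Box\pi-(\Box\phi)\pa_y\pi=F_2(y,\omega,\phi,\pa\phi,X,\pa X).
\end{equation}
The functions $F_i$ are smooth and vanish when $X$ and its derivatives do. At the profile,
\[
\bD=\pa_\tau+U\pa_y,\qquad\Box=D\pa_y^2+2U\pa_\tau\pa_y+\pa_\tau^2-C^2\Delta_{\Sp}.
\]

Extend $\bn$ as the unit normal to the surfaces on which $\tau$ and $y$ are constant. Let $\nabla_\perp$, $\dv_\perp$ and $\Delta_\perp$ be the tangential operators on these surfaces. Define
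\[
M=\frac{\bD y}{c\,\pa_{\bn}y},\qquad\sT=\bD-Mc\,\pa_{\bn},\qquad\sN=c\,\pa_{\bn}-M\bD .
\]
Then $\sT y=0$. Where $M<1$, the field $\sT$ is timelike for $\Box$, and $\sN$ is orthogonal to the level sets of $y$ and points towards increasing $y$. Writing $\equiv$ for equality of principal parts, we have
\begin{equation}\label{frame}
(1-M^2)\bD=\sT+M\sN,\qquad(1-M^2)(\Box+c^2\Delta_\perp)\equiv\sT^2-\sN^2 .
\end{equation}
On the front $Mc=W-J$, and on Guderley's front $M^2=\frac{\gamma-1}{2\gamma}<\frac12$.

\begin{lemma}\label{bc}
On $y=0$,
\begin{gather}
McJ\dv_\perp\bn=\sT J-c\,\sN P+F_3,\label{curv}\\
B\pi=F_4,\qquad B:=(1+\kappa)\sT^2-2M\sT\sN-(1-M^2)c^2\Delta_\perp.\label{B}
\end{gather}
Here $F_3$ is a smooth function of $\omega,X,\phi,\pa\phi$ and of the ambient flow with one derivative. The function $F_4$ depends also on one more derivative of each of these, and vanishes at Guderley's solution. Moreover
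\begin{equation}\label{factor}
B\equiv(\sN-\mu_1\sT)(\sN-\mu_2\sT)+(1-M^2)\Box,\qquad\mu_{1,2}=M\mp\sqrt{M^2-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
Dots denote terms of the kind allowed in $F_3$ or $F_4$. By the definition of $\sT$ and by \eqref{ss},
\[
\bn\cdot\sT u=\bn\cdot\bD u-Mc(\dv u-\dv_\perp u)=-c\,\sN P+Mc\dv_\perp u+\cdots.
\]
By \eqref{RH}, $\bn\cdot\sT u=-\sT J+\cdots$ and $\dv_\perp u=-J\dv_\perp\bn+\cdots$. This gives \eqref{curv}.

The front is transported by $\sT=\pa_\tau+(\xi+u_0-W\bn)\cdot\nabla$. Hence $\sT\bn=\nabla_\perp W+\cdots$, and so $\sT\dv_\perp\bn=\Delta_\perp W+\cdots$. With the ambient state held fixed, \eqref{RH} gives
\[
dW=\frac{(\gamma+1)c}{4M}\,dP,\qquad dJ=\frac{(1+\kappa)c}{2M}\,dP,\qquad(\gamma+1)McJ=2(1-M^2)c^2 .
\]
Apply $\sT$ to \eqref{curv}, insert these identities and multiply by $2M/c$. This gives $BP=\cdots$, and subtracting the profile gives \eqref{B}. Finally, \eqref{frame} gives $B\equiv\sN^2-2M\sT\sN+\kappa\sT^2+(1-M^2)\Box$, which is \eqref{factor}.
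\end{proof}

The symbol of $B$ is the classical dispersion relation of a plane shock in an ideal gas. For $\kappa=0$ we have $\mu_1=0$, so one factor is the Neumann condition. This is the failure of uniform stability. Put $\mu_3=1/M$. Near Guderley's solution,
\begin{equation}\label{mus}
0\le\mu_1\ll1,\qquad\mu_2\approx2M<\mu_3,
\end{equation}
so the three numbers $\mu_i$ are nonnegative and uniformly distinct. We extend them to $\Omega$ independently of $y$.

\section{Growth of high derivatives}\label{sec:growth}

Let $\varpi(y)$ be smooth and nonincreasing, equal to $1$ for $y\le y_*+1$ and to $0$ for $y\ge y_*+2$. At a fixed time define
\[
\|h\|_j=\sum_{|\beta|\le j}\|Z^\beta h\|_{L^2(\Omega)},\quad
\|h\|_{j,\varpi}=\sum_{|\beta|\le j}\|\varpi Z^\beta h\|_{L^2(\Omega)},\quad
|h|_{j,\sigma}=\sum_{|\beta|\le j}\|Z^\beta h|_{y=0}\|_{H^\sigma(\Sp^{n-1})},
\]
and
\[
\cN_k=\|\pi\|_{k,\varpi}+\|X\|_{k-1}+|\phi|_{k,0}.
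\]

\begin{proposition}\label{growth}
There is $\Gamma>0$ such that for every $k\ge4$ the following statements hold with suitable constants $\eps_k,C_k>0$. Let the ambient flow have $C^{k+4}$ norm $\eps\le\eps_k$.

(a) If a smooth solution on $[0,T]$ has $\|\bX\|_{C^m}\le\eps_k$ with $m\ge\frac k2+8$, then $\cN_k(\tau)\le C_ke^{\Gamma\tau}(\cN_k(0)+\eps)$.

(b) If two smooth solutions have $C^{k+8}$ norms at most $\eps_k$, their difference satisfies $\cN_k(\tau)\le C_ke^{\Gamma\tau}\cN_k(0)$.

(c) Smooth solutions of \eqref{lin} satisfy
$\cN_4(\tau)\le C_4e^{\Gamma\tau}\big(\cN_4(0)+\sup_{\tau'\le\tau}e^{-\Gamma\tau'}\|\bF(\tau')\|_{C^6}\big)$.
\end{proposition}

\begin{proof}
We prove (a) first. In this proof $C_0$ denotes constants that depend only on the profile, while $C$ may depend on $k$. The number $\eps_k$ is chosen last. Put
\[
\cR=\eps+\|X\|_{k-1}+|X|_{k-1,0}+|\phi|_{k,0}+\eps_k\cN_k,\qquad\cP_\alpha=\|Z^\alpha\pi\|_{4,\varpi},
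\]
where $\alpha$ is tangential with $|\alpha|=k-4$ in Steps 1--4.

We use the following rule throughout. Differentiate one of the identities \eqref{RH}, \eqref{sym}--\eqref{wave}, \eqref{curv}, \eqref{B}. In any resulting product at most one factor carries more than $m$ derivatives. So each term is either linear, with a coefficient given by the profile, or has a coefficient $O(\eps_k)$, or is an ambient term of size $O(\eps)$. Under $Z^\alpha$ the linear terms change only by the substitution of $Z^\alpha\bX$ for $\bX$. They are therefore estimated with constants $C_0$.

\medskip\noindent\textbf{Step 1: traces.} We claim that
\begin{align}
|X|_{k-1,1/2}+|\phi|_{k,1/2}&\le C(\cN_k+\eps),\label{tr1}\\
|X|_{k-1,0}+|\phi|_{k,0}&\le C\big(\eps+\cN_{k-1}+(\cN_{k-1}\cN_k)^{1/2}\big),\label{tr2}\\
|Z^\alpha X|_{3,1/2}+|Z^\alpha\phi|_{4,1/2}&\le C_0\cP_\alpha+C\cR.\label{tr3}
\end{align}
By \eqref{sym} and \eqref{RH}, the derivatives of $X$ of order $j$ on $y=0$ are functions of derivatives of $\phi$ of order at most $j+1$ and of the ambient flow. So it suffices to estimate $\phi$.

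Since $W=e^\phi(1-\pa_\tau\phi)(1+|\nabla\phi|^2)^{-1/2}$ up to ambient terms, the pressure relation in \eqref{RH} gives $\pa_\tau\phi=\phi-\frac\gamma2\pi$ up to quadratic and ambient terms. This controls every derivative of $\phi$ that contains $\pa_\tau$. In \eqref{curv}, $J$ is a function of $P$ and the ambient flow. So \eqref{curv} expresses $\Delta_{\Sp}\phi$ through $\pa\pi$ and lower order, quadratic and ambient terms. Elliptic regularity on the sphere then controls the purely angular derivatives. After absorbing the quadratic terms we get
\[
|X|_{k-1,\sigma}+|\phi|_{k,\sigma}\le C(|\pi|_{k-1,\sigma}+|\phi|_{k-1,\sigma}+\eps),\qquad\sigma\in\{0,\tfrac12\}.
\]
The trace inequalities give \eqref{tr1} and \eqref{tr2}. The same argument applied to $Z^\alpha\bX$, with the quadratic terms bounded by \eqref{tr1}, gives \eqref{tr3}.

\medskip\noindent\textbf{Step 2: the equations for the material derivative.} Set
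\[
\pi_\alpha=Z^\alpha\pi-(Z^\alpha\phi)\pa_y\pi,\qquad Q=\bD\pi_\alpha .
\]
Apply $Z^\alpha$ to \eqref{wave}. The term with $k-2$ derivatives of $\phi$ cancels in $\Box\pi_\alpha$. Apart from factors of size $O(\eps_k)$, therefore, $\Box\pi_\alpha$ contains at most $k-3$ derivatives of $X$ and $\phi$. Likewise $B\pi_\alpha$ contains at most $k-3$ derivatives of $X$ and $k-2$ derivatives of $\phi$. With Step 1 this gives
\begin{gather}
\|\Box\pi_\alpha\|_{2}+\|\Box\pi_\alpha\|_{H^{3/2}(\Sp^{n-1})}+\|B\pi_\alpha\|_{H^{3/2}(\Sp^{n-1})}\le C\cR,\label{low}\\
|\Box\pi_\alpha|_{2,1/2}+|B\pi_\alpha|^{\rm tan}_{2,1/2}+|\pi_\alpha|_{3,1/2}\le C_0\cP_\alpha+C\cR.\label{bdry}
\end{gather}
Norms on the sphere are taken at $y=0$, and ``tan'' means that only tangential derivatives are counted.

Next, $\Box Q=\bD\Box\pi_\alpha+[\Box,\bD]\pi_\alpha$. Two further derivatives of this expression contain $k$ derivatives of $w$ only in the form $Z^\beta\bD w$ with $|\beta|=k-1$, up to commutators of lower order. By \eqref{transport} such a term can be replaced by $k$ derivatives of $\pi$ and $\phi$ and $k-1$ derivatives of $w$. This is the reason for applying $\bD$. We obtain
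\begin{equation}\label{boxQ}
\|\Box Q\|_{2,\varpi}\le C_0\cP_\alpha+C\cR,\qquad\|\Box Q\|_1\le C\cR .
\end{equation}

On $y=0$, \eqref{frame} gives
\[
(\sN-\mu_3\sT)\bD\equiv-M^{-1}\big(\sT^2+M^2c^2\Delta_\perp+M^2\Box\big).
\]
By \eqref{factor}, $\prod_{i=1}^3(\sN-\mu_i\sT)Q$ is therefore the sum of $-M^{-1}(\sT^2+M^2c^2\Delta_\perp)B\pi_\alpha$, a second order operator applied to $\Box\pi_\alpha$, and a third order operator applied to $\pi_\alpha$. The operator applied to $B\pi_\alpha$ is tangential. Hence, by \eqref{bdry}, the three functions
\[
H_i=\prod_{j\ne i}(\sN-\mu_j\sT)Q
\]
satisfy
\begin{equation}\label{Hi}
\sN H_i=\mu_i\sT H_i+G_i\ \text{ on }y=0,\qquad|G_i|_{0,1/2}\le C_0\cP_\alpha+C\cR .
\end{equation}
By \eqref{boxQ}, also $\|\Box H_i\|_{0,\varpi}\le C_0\cP_\alpha+C\cR$.

\medskip\noindent\textbf{Step 3: energies.} Fix $y_0\in(0,y_*)$. Take a cutoff $\chi$ equal to $1$ for $y\le y_0/2$ and to $0$ for $y\ge y_0$. Take a cutoff $\zeta$ equal to $0$ for $y\le y_0/4$ and to $\varpi$ for $y\ge y_0/2$. Let $E_\alpha$ be the sum of the following wave energies:
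\begin{itemize}
\item those of $H_1,H_2,H_3$, with multiplier $\sT$ and weight $\chi^2$;
\item those of $Z^\beta Q$, $|\beta|=2$, with multiplier $\bD$ and weight $\zeta^2$.
\end{itemize}
Each is comparable to the weighted $L^2$ norm squared of the first derivatives of the function concerned. The flux term that contains $\varpi'$ is nonpositive, because all characteristics move to the right where $\varpi'\ne0$. The other derivatives of the weights are supported where $\varpi=1$. So the standard energy identity gives
\[
E_\alpha'\le C_0\cP_\alpha^2+C\cR^2-\sum_i\int_{y=0}\theta\,\big(\mu_i(\sT H_i)^2+G_i\,\sT H_i\big),
\]
with a smooth density $\theta>0$. For $i=2,3$ half of the first boundary term absorbs the second.

For $i=1$ we know only that $\mu_1\ge0$. Regard $H_2$ and $H_3$ as quadratic forms in $(\sN,\sT)$ applied to $Q$. They span the forms that vanish at $\sN=\mu_1\sT$, and by \eqref{mus} the form $\sT^2-\sN^2$ does not vanish there. So by \eqref{frame}, $\sT H_1$ is a combination of $\sT H_2$, $\sT H_3$, $\Delta_\perp\sT Q$, $\sT\Box Q$ and derivatives of $Q$ of order at most two. The first two terms are absorbed by the remaining half of the dissipation. The last two are bounded by \eqref{bdry}. For the third, duality on the sphere gives
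\[
\Big|\int_{y=0}\tilde\theta\,G_1\Delta_\perp\sT Q\Big|\le C_0|G_1|_{0,1/2}\|\sT Q\|_{H^{3/2}(\Sp^{n-1})}\le C_0\cP_\alpha^2+C\cR^2,
\]
where $\tilde\theta$ is the smooth coefficient that occurs. Thus
\begin{equation}\label{Ealpha}
E_\alpha'\le C_0\cP_\alpha^2+C\cR^2 .
\end{equation}

\medskip\noindent\textbf{Step 4: coercivity.} We show that
\begin{equation}\label{coer}
\cP_\alpha^2\le C_0E_\alpha+C\cR^2 .
\end{equation}
Since the $\mu_i$ are distinct, the $H_i$ span $\sT^2Q$, $\sT\sN Q$ and $\sN^2Q$ up to lower order terms. By \eqref{frame} and \eqref{boxQ}, the first derivatives of $\Delta_\perp Q$ are then controlled as well, with weight $\chi$. Elliptic regularity on the surfaces $y=\text{const}$ and the interior energies give $\|Q\|_{3,\varpi}^2\le C_0E_\alpha+C\cR^2$.

Modulo $\bD$ we have $\sT\equiv-Mc\,\pa_{\bn}$ and $\sN\equiv c\,\pa_{\bn}$. By \eqref{factor}, on $y=0$ and modulo $\bD$ and $\Box$,
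\[
B\equiv(1+2M^2+\kappa M^2)c^2\pa_{\bn}^2\equiv-(1+2M^2+\kappa M^2)c^2\Delta_\perp .
\]
So $\Delta_\perp\pi_\alpha$ is a combination of $B\pi_\alpha$, $\Box\pi_\alpha$, $\pa Q$ and $\pa\pi_\alpha$ there. By \eqref{low},
\[
\|\pi_\alpha|_{y=0}\|_{H^{7/2}(\Sp^{n-1})}\le C_0\|Q\|_{3,\varpi}+C\cR .
\]
In the interior, $c^2\Delta\pi_\alpha=\bD Q-\Box\pi_\alpha$ up to first order terms. The $H^4$ estimate for the Dirichlet problem, applied to $\varpi\pi_\alpha$, bounds the fourth spatial derivatives by $C_0\|Q\|_{3,\varpi}+C\cR$. Time derivatives are recovered from $\bD\pi_\alpha=Q$. This proves \eqref{coer}.

\medskip\noindent\textbf{Step 5: normal derivatives.} Let $\cP^{(j)}$ be the sum of the norms $\|\varpi Z^\beta\pi\|_{L^2}$ with $|\beta|=k$ and at most $j$ factors $\pa_y$. So far we control $\cP^{(4)}$. For $3\le j\le k-2$ and tangential $\alpha$ with $|\alpha|=k-2-j$, put
\[
Q=\bD\pa_y^jZ^\alpha\pi,\qquad q=\|\varpi\pa_y^{j+2}Z^\alpha\pi\|_{L^2}.
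\]
Differentiate \eqref{wave} and treat $w$ as in Step 2. No good unknown is needed, since $\phi$ does not depend on $y$. Among the top order terms of $[\pa_y^j,\Box]$ at the profile, only $jD'\pa_y^{j+1}$ has more than $j$ normal derivatives. Hence
\[
\|\varpi(\Box Q+jD'\pa_yQ)\|_{L^2}\le C_0q+C(\cP^{(j+1)}+\cR).
\]
Let $E_{j,\alpha}$ be the energy of $Q$ with multiplier $\bD$ and weight $\zeta^2$. The term that carries the factor $j$ contributes $-jD'\pa_yQ\,(U\pa_yQ+\pa_\tau Q)$, up to a positive factor and small terms. Since $D'U>0$, this is at most $C(\pa_\tau Q)^2$, and $\pa_\tau Q$ has at most $j+1$ normal derivatives.

For $y\le y_0$ the equation \eqref{wave} can be solved for $\pa_y^2\pi$. So there $\pa_y^{j+2}Z^\alpha\pi$ is bounded by $C(\cP^{(j+1)}+\cR)$ in $L^2$. This bounds the terms with $\zeta'$ in that region. As $U>0$, we conclude that
\[
q^2+E_{j,\alpha}'\le C_0E_{j,\alpha}+C(\cP^{(j+1)}+\cR)^2 .
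\]
The dependence on $j$ is triangular. Put $E^\pi=\sum_\alpha E_\alpha+\sum_j\eta_j\sum_\alpha E_{j,\alpha}$, with $1\gg\eta_3\gg\eta_4\gg\cdots$. Together with \eqref{Ealpha} and \eqref{coer} we get
\begin{equation}\label{Epi}
(E^\pi)'\le C_0E^\pi+C\cR^2,\qquad\|\pi\|_{k,\varpi}^2\le C(E^\pi+\cR^2).
\end{equation}

\medskip\noindent\textbf{Step 6: conclusion.} Let $E^s$ be the sum of the energies of the symmetric system \eqref{sym} for $Z^\alpha X$, over tangential $\alpha$ with $|\alpha|\le k-1$. These products commute with the linear part, and the flux at $y=Y$ has the good sign. So
\[
(E^s)'\le C_0E^s+C\big(\eps_k\|X\|_{k-1}^2+|X|_{k-1,0}^2+|\phi|_{k,0}^2\big).
\]
Also $\|X\|_{k-1}^2\le C(E^s+\cN_{k-1}^2)$. Indeed, for $y\le y_*+1$ the derivatives of $\pi$ are part of $\cN_{k-1}$, and \eqref{transport} can be solved for $\pa_yw$. For $y\ge y_*+1$, \eqref{sym} can be solved for $\pa_yX$.

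Put $\mathcal S^2=\eps^2+\cN_{k-1}^2+\cN_{k-1}\cN_k+\eps_k\cN_k^2$. By \eqref{tr2} we have $\cR^2\le C(E^s+\mathcal S^2)$ and $(E^s)'\le C_0E^s+C\mathcal S^2$. Take $E=E^\pi+KE^s$ with $K$ large, and then take $\eps_k$ small. By \eqref{Epi} and Young's inequality,
\begin{equation}\label{final}
\cN_k^2\le C(E+\eps^2+\cN_{k-1}^2),\qquad E\le C\cN_k^2,\qquad E'\le C_0E+C(\eps^2+\cN_{k-1}^2).
\end{equation}
For $k=4$ we add the inequality $\cN_3'\le C\cN_4$, and Gronwall's lemma gives the claim with some rate $\Gamma_1$. Take $\Gamma=1+\max(\Gamma_1,C_0)$. Then (a) follows from \eqref{final} by induction on $k$.

For (b), subtract the identities satisfied by the two solutions. The difference satisfies identities of the same form, with the principal operators of the first solution. The remaining terms are linear in the same derivatives of the difference as before. Their coefficients equal those of the linearized problem up to $O(\eps_k)$, together with all derivatives that occur. In $\pi_\alpha$ we take the factor $\pa_y\pi$ from the second solution. Steps 1--6 use nothing else, and there is no term $\eps$.

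For (c), the linearized identities hold with at most two derivatives of $\bF$ added. We repeat the case $k=4$ with $\pi_\alpha=\pi$, and with $\|\bF(\tau)\|_{C^6}$ in place of $\eps$.
\end{proof}

\section{Linear problem: high frequencies}\label{sec:high}

Replace $\pa_\tau$ by $s$ in \eqref{lin} and expand in spherical harmonics $Y_\ell$, with $-\Delta_{\Sp}Y_\ell=L^2Y_\ell$. The part of the tangential velocity that is divergence free on the sphere decouples. It solves a scalar transport equation with speed $U>0$ and prescribed inflow value. It has no modes and satisfies all the estimates below, so we omit it.

Write the velocity perturbation as $|\xi|(w_1Y_\ell\,\omega+w_2\nabla Y_\ell/L)$ and the entropy perturbation as $w_3Y_\ell$. For $\ell=0$ there is no $w_2$. With $\bD_s=s+U\pa_y$, the equations are
\begin{equation}\label{ode}
\begin{aligned}
\bD_s\pi+w_1'-Lw_2&=l_0+f_0,&\qquad\bD_sw_1+C^2\pi'&=l_1+f_1,\\
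\bD_sw_2+C^2L\pi&=l_2+f_2,&\bD_sw_3&=l_3+f_3 .
\end{aligned}
\end{equation}
The $l_i$ are linear in $X$, with smooth coefficients that do not depend on $s$ or $\ell$. Put
\[
\Lambda=1+|s|+L,\qquad\|h\|_{(j)}=\sum_{i\le j}\Lambda^{-i}\|\pa_y^ih\|_{L^2(0,Y)} .
\]

\begin{proposition}\label{high}
For each $A>0$ there is $m_A\ge1$ with the following property. If $m\ge m_A$, $|\re s|\le A$ and $\Lambda$ is large enough depending on $m$ and $A$, then smooth solutions satisfy
\[
\|X\|_{(m+1)}+|\phi|\lesssim\Lambda^2(\|f\|_{(m+1)}+|g|).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: reduction to the pressure.} Let $\epsilon=\Lambda^2(\|f\|_{(m+1)}+|g|)$. The boundary condition gives $|X(0)|\lesssim\Lambda|\phi|+|g|$. As in Step 1 of Section \ref{sec:growth}, the pressure relation bounds $s\phi$ and \eqref{curv} bounds $L^2\phi$. For large $\Lambda$ we find
\begin{equation}\label{X0}
\Lambda^2|\phi|+\Lambda|X(0)|+|X'(0)|\lesssim|\pi'(0)|+\Lambda|\pi(0)|+\epsilon\lesssim\Lambda^{3/2}\|\pi\|_{(2)}+\epsilon .
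\end{equation}
By the symmetry of \eqref{ode},
\[
\big(U(C^2|\pi|^2+|w|^2)+2C^2\re\pi\bar w_1\big)'=O(|X|^2+|f|^2).
\]
Since $U>0$, Gronwall's lemma bounds $w$ in $L^2$ by $\pi$, $X(0)$ and $f$. Solving the last three equations of \eqref{ode} for $w'$, we get
\begin{equation}\label{wbound}
\|w\|_{(m+1)}\lesssim\|\pi\|_{(m+1)}+|X(0)|+\|f\|_{(m)} .
\end{equation}
So it suffices to prove $\Lambda\|\pi\|_{(m+1)}\lesssim\epsilon$. If this fails, there is a sequence of solutions with
\[
\Lambda\to\infty,\qquad\Lambda\|\pi\|_{(m+1)}=1,\qquad\epsilon\to0,\qquad(\im s,L)/\Lambda\to(\hat\sigma,\hat L),
\]
where $|\hat\sigma|+\hat L=1$. We pass to subsequences freely. By \eqref{X0} and \eqref{wbound}, $\|w\|_{(m+1)}=O(\Lambda^{-1/2})$.

\medskip\noindent\textbf{Step 2: decoupling.} In this step $O(\Lambda^j)$ denotes a function of $y$ all of whose derivatives are $O(\Lambda^j)$. We omit source terms; they contribute $O(\Lambda)f+O(1)f'$ to the final equation. Let $\Box_s=D\pa_y^2+2Us\pa_y+s^2+C^2L^2$. From \eqref{ode} and \eqref{wave},
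\begin{align*}
w'&=-sw/U+O(1)\pi'+O(\Lambda)\pi+O(1)w,\\
\Box_s\pi&=O(1)\pi'+O(\Lambda)\pi+\mathbf a\cdot w,\qquad\mathbf a=O(\Lambda).
\end{align*}
Differentiate the first equation. In $\Box_sw$ the derivative $\pi''$ occurs only as $D\pi''$, which the second equation eliminates. This gives
\[
\Box_sw=\mathsf e\,w+O(\Lambda)\pi'+O(\Lambda^2)\pi+O(\Lambda)w,\qquad\mathsf e=C^2(L^2-s^2/U^2).
\]
Since $\re s$ is bounded, $|\mathsf e|$ is comparable to $\Lambda^2$. So $v=\pi-\mathsf e^{-1}\mathbf a\cdot w$ satisfies $\Box_sv=O(1)v'+O(\Lambda)v+O(1)w$. That is,
\begin{equation}\label{scalar}
\Box_sv=b_1v'+b_0v+h,\qquad b_1=O(1),\quad b_0=O(\Lambda),\quad\|h\|_{(m)}\to0,\quad\Lambda\|v\|_{(m+1)}\to1 .
\end{equation}
The coefficients $b_0$ and $b_1$ are given by formulas that do not involve $m$.

\medskip\noindent\textbf{Step 3: the sonic point.} Differentiate \eqref{scalar} $m$ times. The function $v_m=\pa_y^mv$ solves
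\[
Dv_m''+(2Us+mD'-b_1)v_m'+(s^2+C^2L^2)v_m=h_m,\qquad\|h_m\|_{L^2}\lesssim\Lambda^m(\Lambda\|v\|_{(m)}+\|h\|_{(m)}).
\]
Multiply by $\chi\bar v_m'$, where $\chi$ is a cutoff near $y_*$, and integrate the real part. The coefficient of $\chi|v_m'|^2$ is $(m-\frac12)D'+2U\re s-\re b_1$. It is at least $1$ if $m_A$ is large. After one integration by parts, and since $\im s^2=O(\Lambda)$, the term with $s^2+C^2L^2$ is bounded by the integral of $\Lambda^2|v_m|^2+\Lambda\chi|v_m||v_m'|$. Away from $y_*$, including on the support of $\chi'$, the equation bounds $v_m'$ directly by lower derivatives.

Thus $\Lambda\|v\|_{(m+1)}\lesssim\Lambda\|v\|_{(m)}+o(1)$. By interpolation,
\begin{equation}\label{mass}
\liminf\Lambda\|v\|_{L^2}>0 .
\end{equation}

\medskip\noindent\textbf{Step 4: propagation.} Let $\mu$ be a semiclassical measure of $\Lambda v$ on $(0,Y)\times\R$, with small parameter $1/\Lambda$ and frequency variable $\eta$ \cite[Chapter 5]{Zwo}. By \eqref{scalar}, no mass escapes to $|\eta|=\infty$, the moment $\int|\eta|^{2m+2}d\mu$ is finite, and $\mu$ is supported where
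\[
\mathfrak p:=(\hat\sigma+U\eta)^2-C^2(\eta^2+\hat L^2)=0 .
\]
On this set $|\hat\sigma+U\eta|$ is comparable to $1+|\eta|$. Consider the Hamilton flow of $\mathfrak p$ divided by $2(\hat\sigma+U\eta)$, with parameter $t$. It satisfies
\[
\dot y=\frac{D\eta+U\hat\sigma}{\hat\sigma+U\eta},\qquad|\dot y-U|\le C,\qquad(D\eta+U\hat\sigma)^2=C^2(\hat\sigma^2+D\hat L^2).
\]
Because $D'>0$, there is at most one point of $\{\mathfrak p=0\}$ with $\dot y=0$, and $\dot\eta\ne0$ there. So the flow has no rest points. The error in \eqref{scalar} is $o(1/\Lambda)$ after semiclassical normalization. The usual commutator argument then shows that on each trajectory
\[
\mu=\varrho(t)\,dt,\qquad|\dot\varrho|\le K\varrho .
\]
Here $K$ depends on $A$ and on the bounds for $b_0$ and $b_1$, but not on $m$.

Follow a trajectory backwards. Then $y$ is eventually monotone, and the trajectory cannot reach $y=Y$, where $\dot y>0$. So either it reaches $y=0$ in finite time, or $y\to y_*$ and $|\eta|\to\infty$. In the second case $\dot\eta=-(D'/2U+o(1))\eta$, so $|\eta|$ grows exponentially. If $(m_A+1)D'(y_*)/U(y_*)>K$, the finite moment forces $\varrho=0$.

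Hence $\mu$ is carried by the trajectory that leaves $y=0$. There is exactly one if $\hat\sigma^2+D(0)\hat L^2\ge0$, and none otherwise.

\medskip\noindent\textbf{Step 5: no concentration at the ends.} Near $y=0$ put
\[
r=\int_0^y\frac{C}{-D},\qquad v=z\exp\Big(i\im s\int_0^y\frac{U}{-D}\Big),\qquad\fe=|z_r|^2+\Lambda^2|z|^2 .
\]
Then \eqref{scalar} becomes
\begin{equation}\label{z}
z_{rr}=\Lambda^2qz+h_1,\qquad\Lambda^2q=-DL^2-(\im s)^2,\qquad|h_1|\lesssim\fe^{1/2}+|h| .
\end{equation}
Let $\hat q=\lim q(0)=-D(0)\hat L^2-\hat\sigma^2$. For small fixed $\nu>0$ we have $\int_0^\nu\fe\lesssim1$. Since $|\fe_r|\lesssim\Lambda\fe+|h|^2/\Lambda$,
\begin{equation}\label{e0}
\fe(0)\lesssim\Lambda\int_0^{1/\Lambda}\fe+o(1)\lesssim\Lambda .
\end{equation}
At the profile $\sT=s$, and $\sN$ acts on $z$ as $\pa_r$ up to a bounded term. So \eqref{B} with $\kappa=0$, together with \eqref{X0}, gives
\begin{equation}\label{zbc}
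\Lambda qz-2iM\frac{\im s}\Lambda z_r=O\big(\Lambda^{-1}(\fe^{1/2}+1)\big)\qquad\text{at }r=0 .
\end{equation}
The numbers $\hat q$ and $\hat\sigma$ are not both zero. Multiplying \eqref{zbc} by $\bar z$ or by $\bar z_r$, we get $\re\bar zz_r(0)=O(\Lambda^{-1})$. Hence for a bounded real cutoff $\chi$, which need not vanish at $r=0$,
\begin{equation}\label{lagr}
\int|(\chi z)_r|^2+\Lambda^2q\chi^2|z|^2=\int\chi_r^2|z|^2+O(\Lambda^{-1}).
\end{equation}
The quantity $\cM=|z_r|^2-\Lambda^2q|z|^2$ satisfies $\cM_r=-\Lambda^2q_r|z|^2+2\re\bar z_rh_1$. We claim that
\begin{equation}\label{noatom}
\lim_{\nu\to0}\limsup\int_0^\nu\fe=0,\qquad\text{and}\qquad\limsup\Lambda^2q(0)|z(0)|^2\le0\ \text{ if }\hat q\le0 .
\end{equation}

If $\hat q>0$, this follows from \eqref{lagr} with a fixed $\chi$. If $\hat q<0$, then $\cM$ is comparable to $\fe$ near $r=0$ and $|\cM_r|\lesssim\cM+|h|^2$. So $\fe$ is bounded there. The same change of variables and the same argument apply near $y=Y$, where $q$ is negative and bounded away from zero. So no mass concentrates at $y=Y$.

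The remaining case $\hat q=0$ is the glancing one. Here $\hat L\ne0$, so $-q_r$ is bounded below by a positive constant. Let $r_0\to0$ be the zero of $q$ if $q(0)>0$, and let $r_0=0$ otherwise. For $r\ge r_0$ we have $|z_r|^2\le\cM$. Hence $\cM_r+K_1\cM+K_1|h|^2\gtrsim\fe$ for some constant $K_1$, and so
\[
\cM(r_0)+\int_{r_0}^r\fe\lesssim\cM(r)+o(1).
\]
Average this over $r\in[\nu,2\nu]$. As $|q|\lesssim\nu$ there, \eqref{lagr} bounds the average of $\cM$ by a constant times $\mu\{\nu/2\le r\le3\nu\}+o(1)$. This measure tends to zero with $\nu$. Therefore
\begin{equation}\label{right}
\cM(r_0)\to0,\qquad\lim_{\nu\to0}\limsup\int_{r_0}^\nu\fe=0 .
\end{equation}
This proves \eqref{noatom} if $r_0=0$.

If $r_0>0$, put $\varsigma=\Lambda^{-2/3}$. Use \eqref{lagr} with $\chi=1$ on $[0,r_0]$, $\chi=0$ beyond $r_0+\varsigma$, and $|\chi_r|\lesssim1/\varsigma$. By \eqref{right},
\[
\int|(\chi z)_r|^2+\int_0^{r_0}\Lambda^2q|z|^2\lesssim\Lambda^{-1}+\varsigma\int_{r_0}^{r_0+\varsigma}\Lambda^2|z|^2=o(\varsigma).
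\]
On $r\le r_0-\varsigma$ we have $q\gtrsim\varsigma$. On the rest of $[0,r_0]$ we apply Poincar\'e's inequality to $\chi z$ and use $\Lambda^2\varsigma^3=1$. This gives $\int_0^{r_0}\fe\to0$, which is the first part of \eqref{noatom}. It also gives $\cM(0)=\cM(r_0)+o(1)\to0$. By \eqref{zbc}, \eqref{e0} and $\hat\sigma\ne0$,
\[
|z_r(0)|^2\lesssim q(0)^2\Lambda^2|z(0)|^2+o(1).
\]
Since $q(0)\to0$, the last two facts force $\Lambda^2q(0)|z(0)|^2\to0$. This proves \eqref{noatom}.

\medskip\noindent\textbf{Step 6: the shock emits nothing.} Suppose $\hat q\le0$, so that $\hat\sigma\ne0$. The flux $\cJ=-(\im s)\im\bar zz_r$ satisfies $|\cJ_r|\lesssim\fe+|h|^2$. By \eqref{e0} and \eqref{noatom}, $\fe(0)=o(\Lambda)$. Multiplying \eqref{zbc} by $\Lambda\bar z$ and taking real parts, we get
\[
2M\cJ(0)=\Lambda^2q(0)|z(0)|^2+o(1)\le o(1).
\]
On the other hand, for small $r>0$ the flux $\cJ$ converges weakly to $\hat\sigma(\hat\sigma+U\eta)\varrho/C$, evaluated on the trajectory that leaves $y=0$. On $\{\mathfrak p=0\}$ near $y=0$ we have $|U\eta|<|\hat\sigma+U\eta|$. So the factor in front of $\varrho$ is bounded below by a positive constant. Letting $r\to0$ and using \eqref{noatom}, we find that $\varrho$ vanishes at the start of the trajectory. Hence it vanishes identically.

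In all cases $\mu=0$ and no mass concentrates at $y=0$ or $y=Y$. So $\Lambda\|v\|_{L^2}\to0$, which contradicts \eqref{mass}.
\end{proof}

\section{Linear problem: decay}\label{sec:decay}

\begin{lemma}\label{fred}
Let $A>0$ and let $m$ be large, depending only on $A$. For each $\ell$, the operator $s\cE+\cA$ is Fredholm of index zero for $\re s>-A-1$, from its natural domain in $H^m(0,Y)\times\mathbb C$. Smooth data give smooth solutions.
\end{lemma}

\begin{proof}
Diagonalize the terms with $\pa_y$ in \eqref{ode}. The component $X_-=w_1-C\pi$ has speed $U-C$, which has a simple zero with positive slope at $y_*$. The other three components have positive speeds. The domain consists of those $\bX$ for which $X_-$ and $(U-C)X_-'$ lie in $H^m$ and the other components lie in $H^{m+1}$.

The operator acting on $X_-$ in its own equation is $(U-C)\pa_y+s+\beta(y)$, where $\beta$ does not depend on $\ell$. Suppose $\re(s+\beta(y_*))+(m-\frac12)(U-C)'(y_*)>0$. By variation of constants and Hardy's inequality, this scalar operator is bijective between the subspaces of functions that vanish to order $m$ at $y_*$. Both subspaces have codimension $m$, so its index is zero.

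The other components enter the equation for $X_-$ compactly, and without these terms the system is triangular. The three regular equations and the unknown $\phi$ add $4$ to the index, and the boundary conditions subtract $4$. For $\ell=0$ both numbers are $3$.

Finally, if the right side of the scalar equation lies in $H^{m+1}$, differentiate it $m$ times. The resulting equation has no nonzero homogeneous solution in $L^2$, and variation of constants gives $X_-\in H^{m+1}$. Iterating gives smoothness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $\re s\ge\Gamma+1$. Apply Proposition \ref{growth}(c) to $e^{s\tau}\bX$ and let $\tau\to\infty$. This shows that $s\cE+\cA$ is injective, hence invertible. It also bounds $\|X\|_{L^2}+|\phi|$ by a power of $\Lambda$ times $\|f\|_{H^7}+|g|$.

By the analytic Fredholm theorem, $\mathsf R(s)=(s\cE+\cA)^{-1}$ is meromorphic in $\re s>-A-1$ for each $\ell$, with poles of finite rank. By Proposition \ref{high}, the poles with $-A\le\re s\le\Gamma+1$ have bounded $\Lambda$. So they occur for finitely many $\ell$ and lie in a compact set.
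\end{proof}

Fix $\delta\in(0,\delta_0)$ such that $\mathsf R$ has no poles with $-\delta\le\re s<0$. Fix $m_0$ so large that Proposition \ref{high} and Lemma \ref{fred} hold with $A=\Gamma+1$ for all $m\ge m_0$. Using a contour around the poles with $\re s\ge0$, define
\[
\Pi=\frac1{2\pi i}\oint\mathsf R(s)\,ds,\qquad\Pi_1=\frac1{2\pi i}\oint s\,\mathsf R(s)\,ds .
\]
These operators are real and bounded on $H^{m_0}$. The range $\cV$ of $\Pi$ consists of smooth functions and has dimension $N$. The identity $\mathsf R(s)-\mathsf R(s')=(s'-s)\mathsf R(s)\cE\mathsf R(s')$ gives
\begin{equation}\label{alg}
\Pi\cE\Pi=\Pi,\qquad\Pi_1\cE\Pi=\Pi\cE\Pi_1=\Pi_1,\qquad\Pi\cA=-\Pi_1\cE,\qquad\cA\Pi=-\cE\Pi_1 .
\end{equation}
It also shows that $\mathsf R(s)\cE\Pi$ is the sum of the principal parts of $\mathsf R$ at these poles. Thus $\mathsf R(s)(I-\cE\Pi)$ is holomorphic in $\re s\ge-\delta$. The eigenvalues of $\cB=\Pi_1\cE|_{\cV}$ are the enclosed poles.

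\begin{proposition}\label{lindecay}
Let $d_0=m_0+6$ and $m\ge m_0$. Let $\bX$ be a smooth solution of \eqref{lin} on $[0,T]$ and put $b=\Pi\cE\bX$. Then $b'=\cB b+\Pi\bF$. For $1\le\tau\le T$,
\[
e^{\delta\tau}\|(\bX-b)(\tau)\|_{C^m}\lesssim\sup_{[0,1]}\|\bX\|_{C^{m+d_0}}+\Big(\int_0^Te^{2\delta\tau'}\|\bF(\tau')\|^2_{C^{m+d_0}}\,d\tau'\Big)^{1/2},
\]
with a constant independent of $T$.
\end{proposition}

\begin{proof}
By \eqref{alg}, $b$ solves the stated equation and $\bX-b$ solves \eqref{lin} with source $(I-\cE\Pi)\bF$. Let $\chi(\tau)$ vanish near $\tau=0$ and equal $1$ for $\tau\ge1$. Then $\chi(\bX-b)$ solves \eqref{lin} with source
\[
(I-\cE\Pi)\bF_1,\qquad\bF_1=\chi\bF+\chi'\cE\bX .
\]
Extend $\bF_1$ smoothly beyond $T$, with support in $\tau\le T+1$ and comparable Sobolev norms \cite{See}. Let $\tilde\bX$ be the inverse Laplace transform of $\mathsf R(s)(I-\cE\Pi)\hat\bF_1(s)$ along $\re s=-\delta$.

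In $\re s\ge-\delta$ the operator $\mathsf R(s)(I-\cE\Pi)$ is holomorphic and polynomially bounded in $\Lambda$. So $\tilde\bX$ vanishes for $\tau\le0$. Proposition \ref{high}, continuity for bounded $\Lambda$, and Plancherel's theorem show that $\tilde\bX$ is smooth and that
\[
\|e^{\delta\tau}\tilde\bX\|_{H^{m+3}}\lesssim\|e^{\delta\tau}(I-\cE\Pi)\bF_1\|_{H^{m+5}},
\]
with space-time norms. By Proposition \ref{growth}(c), $\tilde\bX=\chi(\bX-b)$ on $[0,T]$. Sobolev embedding finishes the proof.
\end{proof}

The next lemma lets us steer the unstable modes without touching the compatibility conditions.

\begin{lemma}\label{control}
The map $\Psi\mapsto\Pi\cE(\Psi,0)$ sends $C_c^\infty((0,Y)\times\Sp^{n-1})$ onto $\cV$.
\end{lemma}

\begin{proof}
For such $\Psi$ we have $\cE(\Psi,0)=(\Psi,0)$ and $\cA(\Psi,0)=(\cA_0\Psi,0)$. So by \eqref{alg} the image is invariant under $\cB$. If it is a proper subspace, there is a nonzero complex functional $\Theta$ on $\cV$ that vanishes on it and satisfies $\Theta\cB=s_0\Theta$ for some $s_0$. By \eqref{alg}, $\Theta\Pi(s_0\cE+\cA)=0$.

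Let $(f,g)$ be smooth. Both ends of $\Omega$ are non-characteristic. So there is a smooth $X$ with $X|_{y=0}=g$ such that $f_1=f-(s_0+\cA_0)X$ vanishes to order $m_0$ at $y=0$ and $y=Y$. Then $\Theta\Pi(f,g)=\Theta\Pi(f_1,0)$. This is zero, because $f_1$ is a limit in $H^{m_0}$ of functions in $C_c^\infty$. Hence $\Theta=0$, a contradiction.
\end{proof}

We choose real $\Psi_1,\dots,\Psi_N$ whose images form a basis of $\cV$. Averaging a right inverse over the rotations, we may assume that their span is rotation invariant.

\section{Proof of the main theorem}\label{sec:proof}

Choose an integer $d$ with $(\Gamma+\delta)(d_0+1)\le\delta d/2$. This is possible because $\Gamma$ and $d_0$ do not depend on the order of differentiation. Put
\[
m=m_0+d+19,\qquad k=m+d+3 .
\]
Then $m\ge\frac k2+8$, and $\cN_k$ controls $\|\bX\|_{C^{m+d}}$. Give $\cV$ an inner product with $\langle\cB b,b\rangle\ge-\frac\delta2|b|^2$.

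A solution of the nonlinear problem solves \eqref{lin} with a source $\bF$ made of quadratic and ambient terms. As long as $\|\bX\|_{C^{m+d_0+1}}\le1$,
\begin{equation}\label{source}
\|\bF\|_{C^{m+d_0}}\lesssim\|\bX\|_{C^m}\|\bX\|_{C^{m+d_0+1}}+\eps e^{-\delta_0\tau}.
\end{equation}

\medskip\noindent\textbf{Proof of (i): the bootstrap.} Let $K\ge1$ be a constant to be fixed. For each $b_0\in\cV$ with $|b_0|\le K\eps$ there is a unique $a$ such that the corrected data satisfy $\Pi\cE\bX(0)=b_0$. We have $|a|\lesssim K\eps$, and the corrected data are compatible. Let $T(b_0)$ be the supremum of the times up to which the solution exists and $b=\Pi\cE\bX$ and $\bX$ satisfy
\begin{equation}\label{boot}
|b(\tau)|\le K\eps e^{-\delta\tau},\qquad\|\bX(\tau)\|_{C^m}\le\eps^{3/4}e^{-\delta\tau}.
\end{equation}
We take $\eps$ small depending on $K$.

Up to that time, Proposition \ref{growth}(a) gives $\|\bX\|_{C^{m+d}}\lesssim K\eps e^{\Gamma\tau}$. For $\tau\ge1$ we interpolate on $[\tau-1,\tau]\times\Omega$ between this bound and \eqref{boot}. For $\tau\le1$ we use it directly. By the choice of $d$,
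\[
\|\bX(\tau)\|_{C^{m+d_0+1}}\lesssim\eps^{3/4}e^{-\delta\tau/2}.
\]
So \eqref{source} gives
\begin{equation}\label{Fbound}
\|\bF(\tau)\|_{C^{m+d_0}}\lesssim\eps^{3/2}e^{-3\delta\tau/2}+\eps e^{-\delta_0\tau},
\end{equation}
with a constant independent of $K$. Proposition \ref{lindecay} and the equation for $b$ now yield $\|\bX(\tau)\|_{C^m}\lesssim K\eps e^{-\delta\tau}$. This strictly improves the second bound in \eqref{boot}.

Hence, if $T(b_0)$ is finite, the solution continues past $T(b_0)$ and the first bound in \eqref{boot} is an equality at that time. Whenever this equality holds, \eqref{Fbound} gives
\[
\frac12\frac d{d\tau}|e^{\delta\tau}b|^2\ge\frac\delta2K^2\eps^2-O(K\eps^2)>0,
\]
provided $K$ is large. We fix such a $K$.

Suppose that $T(b_0)$ is finite for every $b_0$. On bounded time intervals the solution depends continuously on $b_0$ in $C^m$. This follows from Proposition \ref{growth}(b) with $k=4$, the bound in Proposition \ref{growth}(a), and interpolation. Since the exit is transversal, $T$ is continuous, and $T=0$ on the sphere $|b_0|=K\eps$. The map $b_0\mapsto e^{\delta T}b(T)$ is then a retraction of a ball onto its boundary, which is impossible. So $T(b_0)=\infty$ for some $b_0$, and \eqref{decay} holds.

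\medskip\noindent\textbf{Proof of (i): the exterior.} Since $e^Y\ge4R$, \eqref{decay} gives \eqref{phys} in the region $|x|\le2R(-t)^{1/\lambda}$ behind the shock. To reach $t=0$, take $\tau_0\ge0$ and rescale by the symmetry of \eqref{gud} so that the time $-e^{-\lambda\tau_0}$ becomes $-1$. On the annulus $R/2\le|x|\le2R$, the rescaled solution at time $-1$ is $O(\eps e^{-\delta\tau_0})$ close to Guderley's in $C^m$.

By Lemma \ref{profile} and the choice of $R$, Guderley's solution is smooth, with $\bar\rho,\bar p>0$, on the compact set
\[
-1\le t\le0,\qquad\tfrac R2+\tfrac R4(1+t)\le|x|\le2R-\tfrac R4(1+t).
\]
The lateral boundaries of this set are spacelike. By Cauchy stability for symmetric hyperbolic systems, the rescaled solution extends smoothly to it and stays $O(\eps e^{-\delta\tau_0})$ close to Guderley's in $C^{m-4}$. The set contains $\{|x|=R,\ -1\le t\le0\}$. Undoing the scaling and varying $\tau_0$, we therefore cover all remaining points with $0<|x|\le R$ and $t\le0$. The extensions agree on overlaps by local uniqueness. This proves \eqref{phys}.

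\medskip\noindent\textbf{Proof of (ii).} Take two global solutions with the same ambient flow and with $C^m$ norms at most $\eps_0e^{-\delta\tau}$. Let $\bX$, $\bF$, $b$ and $a$ now denote differences. Let $\vartheta$ be the $C^m$ distance between the uncorrected data. Put $m_1=m-d-11$, which is at least $m_0$, and
\[
\Theta_1=\sup_\tau e^{\delta\tau}\|\bX(\tau)\|_{C^{m_1}}<\infty,\qquad\Theta_2=|a|+\vartheta .
\]
Proposition \ref{growth}(b) at order $m-8$ gives $\|\bX\|_{C^{m_1+d}}\lesssim\Theta_2e^{\Gamma\tau}$. Interpolating as before, we obtain
\[
\|\bF(\tau)\|_{C^{m_1+d_0}}\lesssim\eps_0(\Theta_1+\Theta_2)e^{-3\delta\tau/2}.
\]
Here we take $\eps_1$ so small that $C_*\eps_1\le\eps_0$, with $C_*\ge1$. Since $b$ decays exponentially and the spectrum of $\cB$ lies in $\re s\ge0$,
\[
b(\tau)=-\int_\tau^\infty e^{(\tau-\tau')\cB}\Pi\bF(\tau')\,d\tau',\qquad|b(\tau)|\lesssim\eps_0(\Theta_1+\Theta_2)e^{-\delta\tau}.
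\]
For small $\eps_0$, Proposition \ref{lindecay} now gives $\Theta_1\lesssim\Theta_2$. At $\tau=0$ we get $|a|\lesssim\vartheta+|b(0)|\lesssim\vartheta+\eps_0\Theta_2$. Thus $|a|\lesssim\vartheta$, which gives both uniqueness and the Lipschitz bound.

\medskip\noindent\textbf{Proof of (iii).} Let the data be compatible with the ambient state $(1,0,0)$. Keep the formal Taylor series of $\phi$ at $\tau=0$, and replace the ambient state by $(1,0,p_0)$ with a constant $p_0>0$. The Taylor coefficients of $X_0$ at $y=0$ required by Remark \ref{borel} depend smoothly on $p_0$. By Borel's lemma there are compatible data that converge to $(X_0,\phi_0)$ in $C^{k+4}$ as $p_0\to0$.

Apply (i) to these data, after halving $\eps_1$ and doubling $C_*$. None of the constants depends on a lower bound for $p_0$. The vectors $a$ are bounded, and the solutions are bounded in $C^{m+d}$ on bounded intervals of $\tau$. A subsequence converges in $C^m$ to a solution that satisfies \eqref{RH} with $p_0=0$ and the bound \eqref{decay}. The exterior is treated as in (i). \qed

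\begin{proof}[Proof of Corollary \ref{cor}]
Translate the point to the origin. Multiply $\rho$ and $p$ by a constant so that $\rho(0,0)=1$. For small $\nu>0$, the functions
\[
(\rho,\ \nu^{\lambda-1}u,\ \nu^{2\lambda-2}p)(\nu^\lambda t,\nu x)
\]
form an ambient flow. Since $\lambda>1$, its norms tend to zero with $\nu$. Choose a small non-spherical front and compatible data as in Remark \ref{borel}. Then apply Theorem \ref{main} and undo the scaling.
\end{proof}

\begin{remark}
Let $n=2$ and let $\ell_0$ be the largest angular degree of a mode with $\re s\ge0$. Suppose that the data and the ambient flow are invariant under rotation by $2\pi/q$ with $q>\ell_0$. By uniqueness the correction $\sum a_i\Psi_i$ has the same invariance, so it is invariant under all rotations. Thus slightly polygonal fronts with many sides become circular as they collapse, and only the rotation invariant conditions are needed. This is in contrast with the persistent polygons of geometrical shock dynamics \cite{SW}.
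\end{remark}

\end{document}
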